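\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{assumption}[Theorem]{Assumption}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\hF}{\widehat F}

\title[The IDS of non-selfadjoint operators]{An ergodic theorem for determinants and the integrated density of states of non-selfadjoint operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

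\begin{document}
\begin{abstract}
We study ergodic operators of finite range on Cayley graphs of amenable groups, without assuming selfadjointness. If the diagonal entries have a mildly regular law, the eigenvalue distributions of the restrictions to F\o lner sets converge, and the limit does not depend on the F\o lner sequence. Its logarithmic potential is an infimum of Fuglede--Kadison determinants. For banded Toeplitz matrices in any dimension we prove the amoeba formula predicted by Wang, Song and Wang, under a vanishing diagonal noise of any subexponential size. Exponentially small noise does not suffice. For the Hatano--Nelson model with periodic boundary conditions we obtain convergence to the Brown measure in all dimensions. The main tool is an inequality for real stable polynomials.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the eigenvalues of large finite pieces of a periodic or ergodic operator $H$. The underlying space is a Cayley graph of an amenable group $G$, and the pieces are the restrictions $H[Q_n]$ to the sets of a F\o lner sequence. The limit of the normalised eigenvalue counting measures, if there is one, will be called the \emph{integrated density of states} (IDS).

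For selfadjoint $H$ the IDS exists because eigenvalue counting is almost additive: cutting a set into pieces changes the counting function by at most a multiple of the size of the cut. Without selfadjointness this is false. Deleting one entry of a cyclic shift moves all eigenvalues from the unit circle to the origin.

We prove that the IDS nevertheless exists, on every finitely generated amenable group, as soon as the diagonal of $H$ carries some continuous randomness. We also identify it. For irreducible operators on $\ZZ^d$, or on any nilpotent group, it is the measure
\begin{equation}\label{intro}
\frac1{2\pi}\,\Delta_z\inf_{\theta\in\Hom(G,\RR)}\log\Det\big(e^{\theta}He^{-\theta}-z\big),
\end{equation}
where $\Det$ is the Fuglede--Kadison determinant. This takes the place of the Pastur--Shubin trace formula. Keeping only $\theta=0$ would give the Brown measure \cite{Br}, which is in general different. For operators without continuous randomness, such as periodic ones, we obtain the IDS in the limit of vanishing diagonal noise.

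\medskip

The paper is organised as follows. Section 2 introduces the operators and a regularised determinant, which we minimise over diagonal similarities. Section 3 contains an ergodic theorem for this \emph{balanced determinant} and evaluates the limit. In Section 4 we show that, for a matrix with random diagonal, the balanced determinant is close to the true one. The existence of the IDS follows (Theorem \ref{ids}). Section 5 treats Toeplitz matrices on $\ZZ^d$ (Theorem \ref{toeplitz}), periodic boundary conditions (Theorem \ref{torus}) and further examples. Open questions are collected in Section 6.

\medskip

We turn to earlier work. For selfadjoint operators on Cayley graphs, Lenz, Schwarzenberger and Veseli\'c \cite{LSV} derive uniform convergence to the IDS from an ergodic theorem for almost additive functions. Their tiling assumption on the group was removed in \cite{PS}. For positive periodic operators, Li and Thom \cite{LT} prove convergence of the normalised determinants.

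The non-selfadjoint problem is classical for $G=\ZZ$. The limiting spectrum of banded Toeplitz matrices was found by Schmidt and Spitzer \cite{SS}, and the limiting measure by Hirschman \cite{Hi}. Random tridiagonal matrices, including the model of Hatano and Nelson \cite{HN}, were treated by Goldsheid and Khoruzhenko \cite{GK1,GK2}. These proofs use recursions of fixed order, which are not available in higher dimensions.

For Toeplitz matrices on $\ZZ^d$, formula \eqref{intro} was proposed by Wang, Song and Wang \cite{WSW} under the name \emph{amoeba formulation}. Their evidence is a heuristic extension of Szeg\H o's theorem together with numerical experiments, in which a small random local perturbation removes the dependence on the shape of the domain. We know of no earlier proof for $d\ge2$, nor of a general existence theorem for the IDS of non-selfadjoint random operators in these dimensions.

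There is also a large literature on perturbations by small \emph{full} random matrices, see for instance \cite{Sn,BPZ,SV}. Such perturbations couple distant sites and lead to the Brown measure. Diagonal perturbations commute with the similarities $e^\theta$, and this is the source of the infimum in \eqref{intro}.

The upper bound on determinants implicit in \eqref{intro} is easy, and the work lies in the lower bound. Its algebraic part is Proposition \ref{stable}, which we prove by Gurvits' capacity method \cite{Gu}. Closely related inequalities appear in combinatorial optimisation, in particular in \cite{NS,AO}. What matters here is that the loss per row can be made arbitrarily small.

\section{Basics and notation}

Throughout, $G$ is an infinite, finitely generated amenable group with unit $e$ and a left invariant word metric $d$. The ball of radius $R$ around $e$ is $B_R$. For finite $Q\subseteq G$ we put
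\[
Q^{-R}=\{x\in Q\mid d(x,G\setminus Q)>R\},\qquad Q^{+R}=\{x\in G\mid d(x,Q)\le R\}.
\]
A \emph{F\o lner sequence} $(Q_n)$ satisfies $|Q_n^{+R}\setminus Q_n^{-R}|/|Q_n|\to0$ for every $R$.

We fix a range $r\in\NN$. A \emph{kernel} is a map $K\colon G\times G\to\CC$ with $K(x,y)=0$ for $d(x,y)>r$. Sets are \emph{separated} if their mutual distances exceed $r$. We write $K[I,J]$ for the submatrix with rows $I$ and columns $J$, and $K[I]=K[I,I]$. The empty matrix has determinant one. The translates of $K$ are $K^x(y,y')=K(xy,xy')$. A random kernel is \emph{stationary} if its law is invariant under translations, and \emph{log-integrable} if $\EE\log^+|K(x,y)|<\infty$ for all $x,y$.

\begin{assumption}\label{ass}
$H$ is a stationary and ergodic random kernel whose entries are bounded by a constant, and $(Q_n)$ is a F\o lner sequence.
\end{assumption}

\begin{Definition}
A random kernel or matrix is \emph{regular} if there are $s\in(0,1]$ and $C_0$ such that the conditional law $\mu$ of each diagonal entry, given all other entries, almost surely satisfies
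\[
\int|v-a|^{-s}\,d\mu(v)\le C_0\qquad\text{for all }a\in\CC .
\]
We call $H$ \emph{irreducible} if there are $\kappa\in(0,1]$ and a finite set $S_0$, generating $G$ as a semigroup, with $|H(e,y)|\ge\kappa$ almost surely for $y\in S_0$. We call $H$ \emph{periodic} if it is not random, and \emph{symmetric} if $H(x,y)=H(y,x)$. A \emph{noise} is a regular diagonal kernel $\xi$, independent of $H$, with i.i.d.\ entries of modulus at most one.
\end{Definition}

Any law with a bounded density on $[-1,1]$, or on the unit disc, gives a noise. For $\sigma>0$ the kernel $H+\sigma\xi$ is regular with constant $C_0\sigma^{-s}$. It is ergodic because i.i.d.\ fields are mixing.

Let $M$ be a matrix indexed by a finite set $Q$. For $\phi\colon Q\to\RR$ we put $M_\phi(x,y)=e^{\phi(x)-\phi(y)}M(x,y)$, and we use the same notation for kernels. For $t>0$ let
\[
F_t(M)=\tfrac12\log\det(t^2+MM^*),\qquad \hF_t(M)=\inf_\phi F_t(M_\phi).
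\]
We refer to $\hF_t$ as the (logarithmic) \emph{balanced determinant}. With $\phi(I)=\sum_{x\in I}\phi(x)$, the Cauchy--Binet formula gives
\begin{equation}\label{CB}
e^{2F_t(M_\phi)}=\sum_{I,J\subseteq Q,\ |I|=|J|}t^{2|Q\setminus I|}\,e^{2\phi(I)-2\phi(J)}\,|\det M[I,J]|^2 .
\end{equation}

\begin{Lemma}\label{basic}
\begin{itemize}
\item[(a)] The function $\phi\mapsto F_t(M_\phi)$ is convex, and
\[
|F_t(M_{\phi+\psi})-F_t(M_\phi)|\le\sum_{x,y:\,M(x,y)\ne0}|\psi(x)-\psi(y)| .
\]
Moreover $F_t(M_\psi)\ge F_{t'}(M)$ if $t'\le te^{-2\|\psi\|_\infty}$.
\item[(b)] We have $\log|\det M|\le\hF_t(M)\le F_t(M)$ and $|F_t(M')-F_t(M)|\le|Q|\,\|M'-M\|/t$.
\item[(c)] For a kernel $K$ put
\[
f(K,Q)=F_t(K[Q])-|Q|\log t,\qquad b(K)=\log\Big(1+t^{-2}\sum_y\big(|K(e,y)|^2+|K(y,e)|^2\big)\Big).
\]
Then $f(K,\cdot)$ is non-negative and additive over separated sets. For $Q'\subseteq Q$,
\[
0\le f(K,Q)-f(K,Q')\le\sum_{x\in Q\setminus Q'}b(K^x).
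\]
\item[(d)] For all $t,\epsilon>0$ there are $R$ and a continuous function $g\ge0$ of $K[B_R]$ such that, for all $K$ and $Q$,
\[
\sum_{x\in Q^{-R}}g(K^x)\le f(K,Q)\le\sum_{x\in Q^{+R}}g(K^x)+\epsilon\sum_{x\in Q}b(K^x).
\]
\end{itemize}
\end{Lemma}
We postpone the proof to the appendix.

Let $K$ be stationary and log-integrable. Then $b(K)$ and $g(K)\le f(K,B_R)$ are integrable. By (d) and the mean ergodic theorem, $F_t(K[Q_n])/|Q_n|$ converges in $L^1$ to an invariant random variable which does not depend on $(Q_n)$. Its mean $D_t(K)$ obeys
\begin{equation}\label{Dg}
D_t(K)\le\log t+\EE g(K)+\epsilon\,\EE b(K).
\end{equation}
We define
\[
\log\Det K=\inf_{t>0}D_t(K)\in[-\infty,\infty).
\]
If $K$ is bounded, polynomial approximation gives $D_t(K)=\frac12\EE\langle\delta_e,\log(t^2+KK^*)\delta_e\rangle$. Thus $\Det K$ is then the Fuglede--Kadison determinant.

Finally, $\nu(M)$ denotes the normalised counting measure of the eigenvalues of $M$, with algebraic multiplicities. Its \emph{potential} is
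\[
U(M,z)=|Q|^{-1}\log|\det(M-z)|,\qquad\text{so that}\qquad \nu(M)=\tfrac1{2\pi}\Delta U(M,\cdot).
\]

\begin{Lemma}\label{potential}
Let $M_n$ be random matrices with uniformly bounded norms and let $u$ be a non-random function. If $\EE|U(M_n,z)-u(z)|\to0$ locally in Lebesgue measure, then $\frac1{2\pi}\Delta u$ is a probability measure, and $\nu(M_n)$ converges to it weakly in probability.
\end{Lemma}
\begin{proof}
Since $\log|z|$ is locally square integrable, the potentials are uniformly bounded in $L^2_{\rm loc}(\CC)$. Hence $\EE\int_D|U(M_n,z)-u(z)|\,dz\to0$ for every disc $D$. Now test against Laplacians of smooth functions with compact support.
\end{proof}

\section{An ergodic theorem}

The eigenvalues of all matrices $H[Q]$ are determined by the principal minors of $H$. This suggests the following definition.

\begin{Definition}
A \emph{companion} of $H$ is a log-integrable random kernel $\tilde H$, possibly defined on a larger probability space, such that $(H,\tilde H)$ is jointly stationary and $\det\tilde H[Q]=\det H[Q]$ almost surely for all finite $Q$. We put
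\[
u_H(z)=\inf\{\log\Det(\tilde H-z)\mid \tilde H\text{ is a companion of }H\}.
\]
\end{Definition}

Expansion in principal minors shows that
\begin{equation}\label{same}
\det(\tilde H[Q]+D)=\det(H[Q]+D)\qquad\text{for every diagonal matrix }D .
\end{equation}
A \emph{gauge field} is a random function $\phi\colon G\to\RR$ with $\phi(e)=0$ whose increments are integrable and jointly stationary with $H$. Then $H_\phi$ is a companion, and $\theta(x)=\EE\phi(x)$ is a homomorphism. Every $\theta\in\Hom(G,\RR)$ is itself a gauge field.

\begin{Theorem}\label{ergthm}
Assume \ref{ass}. Then for every $z\in\CC$
\[
\lim_{t\to0}\liminf_{n\to\infty}\frac{\EE\hF_t(H[Q_n]-z)}{|Q_n|}
=\lim_{t\to0}\limsup_{n\to\infty}\frac{\EE\hF_t(H[Q_n]-z)}{|Q_n|}=u_H(z).
\]
Furthermore,
\begin{equation}\label{formula}
u_H(z)=\inf_{\theta\in\Hom(G,\RR)}\log\Det(H_\theta-z)
\end{equation}
holds in each of the following cases:
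\begin{itemize}
\item[(i)] $H$ is irreducible and $G$ is nilpotent;
\item[(ii)] $H$ is irreducible and periodic;
\item[(iii)] $H$ is symmetric. In this case the infimum is attained at $\theta=0$.
\end{itemize}
\end{Theorem}

The proof uses three propositions. The first says that the balanced determinant is essentially determined by the principal minors.

\begin{Proposition}\label{stable}
For every complex $m\times m$ matrix $M$ and all $t,\tau>0$,
\[
e^{2\hF_t(M)}\le\Big(1+\frac{t^2}{\tau^2}\Big)^m\sum_I\tau^{2(m-|I|)}|\det M[I]|^2 .
\]
\end{Proposition}
\begin{proof}
Call a polynomial \emph{stable} if it vanishes identically or has no zero with all variables in the open upper half plane. Stability is preserved by multiplying a variable by a positive number, identifying two variables, differentiating, and giving a variable a real value \cite[Lemma 2.4]{Wa}. Consider
\[
P(x,y)=\det\big(\operatorname{diag}(x)+M\operatorname{diag}(y)M^*\big)
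=\sum_{|I|=|J|}|\det M[I,J]|^2\prod_{i\notin I}x_i\prod_{j\in J}y_j .
\]
It is stable, since a matrix with positive definite imaginary part is invertible. It has non-negative coefficients and degree at most one in each variable.

For any polynomial $p$ in $x_1,y_1,\dots,x_k,y_k$ with these three properties let
\[
\operatorname{cap}(p)=\inf_{w\in(0,\infty)^k}\frac{p(t^2w,w)}{w_1\cdots w_k}.
\]
Taking $w=e^{-2\phi}$ in \eqref{CB} gives $\operatorname{cap}(P)=e^{2\hF_t(M)}$.

Write $p=\alpha+\beta x_k+\gamma y_k+\delta x_ky_k$, where the coefficients are polynomials in the other variables, and put $p'=\tau^2\beta+\gamma$. This is the derivative at $v=0$ of $p$ with $(x_k,y_k)=(\tau^2v,v)$. Hence $p'$ has the same three properties.

Now fix positive values of the other variables. The equation $p=0$ gives
\[
\operatorname{Im}y_k=\frac{\alpha\delta-\beta\gamma}{|\gamma+\delta x_k|^2}\operatorname{Im}x_k ,
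\]
so stability excludes $\alpha\delta>\beta\gamma$. Together with the Cauchy--Schwarz inequality this yields
\[
\inf_{v>0}\Big(\frac\alpha v+t^2\beta+\gamma+t^2\delta v\Big)
=t^2\beta+\gamma+2t\sqrt{\alpha\delta}
\le\big(t\sqrt\beta+\sqrt\gamma\big)^2
\le\Big(1+\frac{t^2}{\tau^2}\Big)(\tau^2\beta+\gamma).
\]
Therefore $\operatorname{cap}(p)\le(1+t^2/\tau^2)\operatorname{cap}(p')$.

Apply this $m$ times, starting from $P$. The surviving monomials contain exactly one of $x_i,y_i$ for each $i$. These are the terms with $I=J$, and they acquire the factor $\tau^{2(m-|I|)}$.
\end{proof}

\begin{Proposition}\label{limit}
Assume \ref{ass}. For all $z\in\CC$ and $t>0$ there is a companion $\tilde H$ with
\[
D_t(\tilde H-z)\le\liminf_{n\to\infty}\frac{\EE\hF_t(H[Q_n]-z)}{|Q_n|}.
\]
If $H$ is irreducible, one can take $\tilde H=H_\phi$ for a gauge field $\phi$.
\end{Proposition}
\begin{proof}
Pass to a subsequence which realises the lower limit. Choose $\phi_n\colon G\to\RR$, vanishing outside $Q_n$, such that $H_n=H_{\phi_n}$ satisfies
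\[
F_t(H_n[Q_n]-z)\le\hF_t(H[Q_n]-z)+1 .
\]
A measurable choice is obtained by using rational values. Comparison with $\phi=0$ gives $f(H_n-z,Q_n)\le C|Q_n|$.

The pairs $\{x,y\}\subseteq Q_n$ with $0<d(x,y)\le r$ can be divided into a bounded number of families of separated sets. By \eqref{CB} we have $f(H_n-z,\{x,y\})\ge\log^+(|H_n(x,y)|/t)$. Since the diagonal of $H_n$ is bounded, Lemma \ref{basic}(c) yields
\begin{equation}\label{tight}
\sum_{x,y\in Q_n}\log^+|H_n(x,y)|\le C|Q_n| .
\end{equation}

Let $x_n$ be uniformly distributed in $Q_n$ and independent of $H$. For fixed $R$ we have $x_n\in Q_n^{-R}$ with probability tending to one. Hence \eqref{tight} shows that the pairs $(H^{x_n},H_n^{x_n})$ are tight in the product topology. Along a further subsequence they converge in law to a pair $(H,\tilde H)$, whose first member has the original law.

The pair is stationary, because the laws of $x_n$ and $x_ny$ are asymptotically equal in total variation. By \eqref{tight} and Fatou's lemma, $\tilde H$ is log-integrable. Equality of principal minors is a closed condition, so $\tilde H$ is a companion.

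The function $g$ of Lemma \ref{basic}(d) is continuous and non-negative. The first inequality there and \eqref{Dg} give
\[
\liminf_{n\to\infty}\frac{\EE F_t(H_n[Q_n]-z)}{|Q_n|}\ge\log t+\EE g(\tilde H-z)\ge D_t(\tilde H-z)-\epsilon\,\EE b(\tilde H-z).
\]
As $\epsilon$ is arbitrary, the first claim follows.

Let $H$ be irreducible. Given $y,y'\in G$, choose a path $y=y_0,\dots,y_k=y'$ with $y_{i-1}^{-1}y_i\in S_0$. Then
\[
\phi_n(xy)-\phi_n(xy')\le\sum_{i=1}^k\big(\log^+|H_n(xy_{i-1},xy_i)|-\log\kappa\big),
\]
and the roles of $y$ and $y'$ can be exchanged. By \eqref{tight}, the functions $\phi_n(x_n\,\cdot)-\phi_n(x_n)$ are tight and their limit points are integrable. Including them in the passage to the limit produces a gauge field $\phi$ with $\tilde H=H_\phi$.
\end{proof}

\begin{Proposition}\label{gauge}
Assume \ref{ass}, and let $G$ be nilpotent or $H$ be periodic. If $\phi$ is a gauge field with mean $\theta$, then $D_t(H_\phi-z)\ge\log\Det(H_\theta-z)$ for all $z$ and $t$.
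\end{Proposition}
\begin{proof}
By Lemma \ref{basic}(a) and Jensen's inequality we may replace $\phi$ by $\EE(\phi\mid H)$. This settles the periodic case.

In general, put $\pi_xh(H)=h(H^x)$ for $h\in L^1$. Then $\beta=\phi-\theta$ has mean zero and is a cocycle, that is, $\beta(xy)=\beta(x)+\pi_x\beta(y)$. For an ergodic action of a nilpotent group, every such cocycle is a limit of coboundaries $x\mapsto\pi_xh-h$, in $L^1$ for each $x$. This is known, cf.\ \cite{BRS}, and we recall the argument.

For $c$ in the centre $Z$ of $G$, the equality $\beta(cx)=\beta(xc)$ reads
\begin{equation}\label{centre}
(\pi_c-1)\beta(x)=(\pi_x-1)\beta(c).
\end{equation}
Thus $\pi_c\beta-\beta$ is a coboundary. Let $\beta'$ be the conditional expectation of $\beta$ with respect to the $Z$-invariant events. It is again a cocycle, and by the mean ergodic theorem for $Z$ the difference $\beta'-\beta$ is a limit of coboundaries. Equation \eqref{centre} for $\beta'$ shows that $\beta'(c)$ is $G$-invariant, hence zero. So $\beta'$ is a cocycle for an ergodic action of $G/Z$, and induction on the nilpotency class applies.

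By density we may take $h$ bounded. Put $\psi(x)=\pi_xh$. Given $\epsilon>0$, Lemma \ref{basic}(a) shows that, for suitable $h$ and $t'>0$,
\[
D_t(H_\phi-z)+\epsilon\ge D_t(H_{\theta+\psi}-z)\ge D_{t'}(H_\theta-z)\ge\log\Det(H_\theta-z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergthm}]
The limits in $t$ exist by monotonicity, and by Proposition \ref{limit} they are at least $u_H(z)$. For a companion $\tilde H$ and $\tau>0$, Proposition \ref{stable}, \eqref{same} and \eqref{CB} give
\[
\hF_t(H[Q_n]-z)\le F_\tau(\tilde H[Q_n]-z)+\frac{t^2}{2\tau^2}|Q_n| .
\]
Hence both limits are at most $D_\tau(\tilde H-z)$. Taking the infimum over $\tau$ and $\tilde H$ proves the first assertion.

In \eqref{formula} the inequality $\le$ always holds, since $H_\theta$ is a companion. In cases (i) and (ii) the converse follows from the first assertion and Propositions \ref{limit} and \ref{gauge}. If $M$ is a symmetric matrix, then $M_{-\phi}$ is the transpose of $M_\phi$. The convex function $\phi\mapsto F_t(M_\phi)$ is then even, so $\hF_t(M)=F_t(M)$. This proves (iii).
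\end{proof}

\section{Approximation of the IDS}

We can now state the main result.

\begin{Theorem}\label{ids}
Assume \ref{ass}. Then $u_H$ is locally integrable, and $\nu_H=\frac1{2\pi}\Delta u_H$ is a probability measure on $\CC$.
\begin{itemize}
\item[(a)] If $H$ is regular, then $u_H$ is finite and
\[
\lim_{n\to\infty}\EE\,\bigg|\frac{\log|\det(H[Q_n]-z)|}{|Q_n|}-u_H(z)\bigg|=0\qquad\text{for every }z\in\CC .
\]
In particular $\nu(H[Q_n])\to\nu_H$ weakly in probability.
\item[(b)] For arbitrary $H$ and every noise $\xi$ we have $\nu_{H+\sigma\xi}\to\nu_H$ weakly as $\sigma\to0$.
\end{itemize}
\end{Theorem}

For an $m\times m$ matrix put $Z_\tau(M)=\sum_I\tau^{m-|I|}|\det M[I]|$. Proposition \ref{stable} implies
\begin{equation}\label{FZ}
\hF_t(M)\le\log Z_\tau(M)+\frac{mt^2}{2\tau^2}.
\end{equation}
The next estimate plays the role of a Wegner estimate. Its proof uses fractional moments in the manner of \cite{AM}.

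\begin{Proposition}\label{wegner}
Let $M$ be a bounded regular random $m\times m$ matrix. Then for all $t,\tau>0$
\begin{gather}
\EE\log Z_\tau(M)\le\EE\log|\det M|+mC_0\tau^s/s,\label{w1}\\
0\le\EE\big(\hF_t(M)-\log|\det M|\big)\le m\big(t/2+C_0t^{s/2}/s\big).\label{w2}
\end{gather}
\end{Proposition}
\begin{proof}
By regularity and induction on $|I|$, all principal minors are almost surely non-zero. Let $x_1,\dots,x_k$ be the indices outside $I$. Removing them in this order and taking Schur complements gives
\[
\frac{\det M[I]}{\det M}=\prod_{i=1}^k\big(M(x_i,x_i)-a_i\big)^{-1},
\]
where $a_i$ does not depend on $M(x_j,x_j)$ for $j\le i$. Taking conditional expectations for $i=1,2,\dots,k$ in turn, we obtain $\EE|\det M[I]/\det M|^s\le C_0^k$. Since $s\le1$,
\[
\EE\big(Z_\tau(M)/|\det M|\big)^s\le(1+C_0\tau^s)^m .
\]
Jensen's inequality gives \eqref{w1}. For \eqref{w2} use \eqref{FZ} with $\tau=\sqrt t$.
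\end{proof}

\begin{Proposition}\label{small}
Fix the law of the noise and a constant $C_1$. There are $\lambda(\sigma),\delta(\sigma)>0$, tending to zero with $\sigma$, such that for small $\sigma$ and all non-random $m\times m$ matrices with $\|M\|\le C_1$,
\[
\hF_{\sigma^2}(M)\le(1-\lambda(\sigma))\,\EE\log|\det(M+\sigma\xi)|+\delta(\sigma)m .
\]
\end{Proposition}
\begin{proof}
Let $M'=M+\sigma\xi$. Expansion gives $|\det M[I]|\le\sum_{J\subseteq I}\sigma^{|I\setminus J|}|\det M'[J]|$, and hence $Z_\sigma(M)\le Z_{2\sigma}(M')$. Put $\tau=\sigma/\log(1/\sigma)$ and define $\lambda$ by $\tau^{1-\lambda}=2\sigma$. Then $\lambda\to0$, and by H\"older's inequality
\[
Z_{2\sigma}(M')\le Z_\tau(M')^{1-\lambda}Z_1(M')^\lambda\le Z_\tau(M')^{1-\lambda}(2+C_1)^{\lambda m}.
\]
By \eqref{FZ} we have $\hF_{\sigma^2}(M)\le\log Z_\sigma(M)+m\sigma^2/2$. Now apply \eqref{w1} to $M'$. The claim follows with $\delta=\sigma^2/2+\lambda\log(2+C_1)+C_0(\tau/\sigma)^s/s$.
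\end{proof}

\begin{proof}[Proof of Theorem \ref{ids}]
(a) Fix $z$ and let $U_n=U(H[Q_n],z)$. By \eqref{w2} and Theorem \ref{ergthm} we have $\EE U_n\to u_H(z)$. This limit is finite, by \eqref{w2} and $\hF_1\ge0$. For a companion $\tilde H$ and $t>0$, \eqref{same} gives
\[
U_n\le|Q_n|^{-1}\,\EE\big(F_t(\tilde H[Q_n]-z)\,\big|\,H\big).
\]
The right hand side converges in $L^1$ to an invariant function of $H$. By ergodicity this function is the constant $D_t(\tilde H-z)$. Hence $\EE(U_n-u_H(z))^+\to0$. Together with the convergence of the means this proves convergence in $L^1$, and Lemma \ref{potential} applies.

(b) Let $u_\sigma=u_{H+\sigma\xi}$. By (a), \eqref{same} and Lemma \ref{basic}(b),
\[
u_\sigma(z)\le D_t(\tilde H-z)+\sigma/t
\]
for every companion $\tilde H$ of $H$ and every $t$. On the other hand, Proposition \ref{limit} and Proposition \ref{small}, applied conditionally on $H$, give
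\[
u_H(z)\le(1-\lambda(\sigma))u_\sigma(z)+\delta(\sigma).
\]
Thus $u_\sigma\to u_H$ pointwise. As in Lemma \ref{potential}, the functions $u_\sigma$, $\sigma\le1$, are bounded in $L^2_{\rm loc}$, so they converge in $L^1_{\rm loc}$. The measures $\nu_{H+\sigma\xi}$ are supported in a fixed disc, and the remaining assertions follow.
\end{proof}

\begin{Corollary}
If $H$ is regular, then $|u_H(z)-u_H(z')|\le C|z-z'|^{s/(s+2)}$ for $|z-z'|\le1$.
\end{Corollary}
\begin{proof}
By \eqref{w2} and Lemma \ref{basic}(b), the left hand side is at most $|z-z'|/t+Ct^{s/2}$ for $0<t\le1$. Take $t=|z-z'|^{2/(s+2)}$.
\end{proof}

\section{Applications}

\subsection{Toeplitz matrices}
Let $G=\ZZ^d$ with the metric of the maximum norm. A periodic kernel has the form $T(x,x+k)=a_k$, and its symbol is $p(w)=\sum_ka_kw^k$. We assume that $T$ is irreducible. Then $0$ is an interior point of the Newton polytope $\mathcal N$, the convex hull of $\{k\mid a_k\ne0\}$. By Fourier transformation, \eqref{formula} becomes
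\begin{equation}\label{ronkin}
u_T(z)=\inf_{\theta\in\RR^d}\int_{[0,2\pi]^d}\log\big|p(e^{\theta_1+i\alpha_1},\dots,e^{\theta_d+i\alpha_d})-z\big|\,\frac{d\alpha}{(2\pi)^d}.
\end{equation}
The integral is the Ronkin function of $p-z$, and \eqref{ronkin} is the potential predicted in \cite{WSW}. Theorem \ref{ids}(b) sends the noise to zero after the volume has tended to infinity. Here the two limits can be taken together.

\begin{Theorem}\label{toeplitz}
Let $Q_n\subseteq\ZZ^d$ be finite sets and let $L_n\to\infty$ be such that $|Q_n^{-L_n}|/|Q_n|\to1$. Let $\xi$ be a noise, and suppose that $\sigma_n\to0$ and $\log(1/\sigma_n)=o(L_n)$. Then
\[
\nu\big((T+\sigma_n\xi)[Q_n]\big)\to\tfrac1{2\pi}\Delta u_T\qquad\text{weakly in probability.}
\]
\end{Theorem}

If $Q_n=n\Omega\cap\ZZ^d$ for a bounded Jordan measurable set $\Omega$ of positive volume, any $L_n\to\infty$ with $L_n=o(n)$ is admissible. The theorem then applies whenever $\sigma_n\to0$ and $\sigma_n=e^{-o(n)}$, whatever the shape of $\Omega$.

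We will use the following minors. Let $A$ be the sum of $T$ and a diagonal kernel, and let $k$ be a vertex of $\mathcal N$. Order a finite set $X$ by a linear functional which attains its maximum on $\mathcal N$ only at $k$. Then $A[X,X+k]$ is triangular with diagonal entries $a_k$. If $X\cup(X+k)\subseteq B$, then \eqref{CB} gives
\begin{equation}\label{frozen}
F_t(A[B]_\phi)\ge|X|\log|a_k|+\sum_{x\in X}\big(\phi(x)-\phi(x+k)\big)+|B\setminus X|\log t .
\end{equation}
In particular $\log\Det(T_\theta-z)\ge\max_k(\log|a_k|-\theta\cdot k)$, where $k$ runs over the vertices. So $u_T$ is locally bounded.

\begin{proof}[Proof of Theorem \ref{toeplitz}]
Let $U_n(z)$ be the potential of the perturbed matrix. By Lemma \ref{basic}(b),
\[
U_n(z)\le|Q_n|^{-1}F_t(T_\theta[Q_n]-z)+\sigma_n/t
\]
for all $\theta$ and $t$. Hence $\limsup_nU_n(z)\le u_T(z)$, uniformly in $\xi$. By Proposition \ref{small} and Lemma \ref{potential} it remains to prove that
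\begin{equation}\label{goal}
\big(u_T(z)-|Q_n|^{-1}\hF_{\sigma_n^2}(T[Q_n]-z)\big)^+\to0\qquad\text{locally in measure.}
\end{equation}

We let $z$ range over a disc and drop the index $n$. Put $A=T-z$, $t=\sigma^2$ and $\Lambda=\log(1/t)$. Choose integers $\ell$ with $\Lambda=o(\ell)$ and $\ell=o(L)$, and let
\[
X=\{0,\dots,\ell-1\}^d,\qquad B=X^{+r},\qquad \ell'=\ell+3r,\qquad W=Q^{-\ell'} .
\]
We have to bound $F_t(A[Q]_\phi)$ from below, and may assume that it is at most $F_t(A[Q])\le C|Q|$. For $x\in W$ put $h(x)=\ell'^{-d}F_t(A[x+B]_\phi)$.

\emph{Step 1: decomposition into cubes.}
For a residue class $\rho$ modulo $\ell'\ZZ^d$, the cubes $x+B$ with $x\in W\cap\rho$ are separated. Let $Y_\rho$ be the set of points of $Q$ at distance more than $r$ from all of them. It is disjoint from $Q^{-2\ell'}$, so $|Y_\rho|=o(|Q|)$. At most $C|Q|/\ell$ points of $Q$ lie neither in a cube nor in $Y_\rho$.

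We apply Lemma \ref{basic}(c), use $F_t(A[Y_\rho]_\phi)\ge\log|\det A[Y_\rho]|$, and average over $\rho$. This gives
\begin{equation}\label{cubes}
F_t(A[Q]_\phi)\ge\sum_{x\in W}h(x)-\epsilon(z)|Q|,\qquad
\epsilon(z)=\frac{C\Lambda}{\ell}+\frac1{\ell'^d|Q|}\sum_\rho\log^-|\det A[Y_\rho]| .
\end{equation}
Similarly $h(x)\ge-\eta(z)$, where $\eta(z)=\ell'^{-d}\log^-|\det A[B]|$. Neither $\epsilon$ nor $\eta$ depends on $\phi$.

Every $m\times m$ matrix satisfies $\int_\CC\log^-|\det(M-z)|\,dz\le\pi m/2$. Thus $\epsilon\to0$ in $L^1$ on the disc, and $\eta$ is bounded in $L^1$. Fix a large constant $\Theta$. From now on we consider only those $z$ with $\epsilon(z)+\eta(z)\le\Theta$. The other points form a set of measure $O(1/\Theta)$. The constants below may depend on $\Theta$.

\emph{Step 2: an a priori bound.}
Let $\psi(x)=\ell'^{-d}\sum_{y\in X}\phi(x+y)$. By \eqref{frozen} and $h\ge-\Theta$, we have $h(x)\ge(\psi(x)-\psi(x+k))^+-C$ for each vertex $k$. Hence \eqref{cubes} implies
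\[
\sum_{x\in W}\big(\psi(x)-\psi(x+k)\big)^+\le C|Q| .
\]
As $0$ is interior to $\mathcal N$, the semigroup generated by the vertices is a subgroup of finite index. It contains $q\ZZ^d$ for some $q\in\NN$. Writing $qe_j$ and $-qe_j$ as sums of vertices, we get
\[
\sum_{x\in Q^{-L/5}}|\psi(x+qe_j)-\psi(x)|\le C|Q| .
\]
Let $\tilde\psi(x)$ be the average of $\psi$ over $x+\{0,\dots,q-1\}^d$. Its forward differences then satisfy
\begin{equation}\label{BV}
\sum_{x\in Q^{-L/4}}|\nabla_j\tilde\psi(x)|\le C|Q|,\qquad j=1,\dots,d .
\end{equation}

\emph{Step 3: averaging.}
Choose $\chi\colon\ZZ^d\to[0,1]$ with Lipschitz constant $2/L$ which equals one on $Q^{-L}$ and vanishes outside $Q^{-L/2}$. Let $\omega$ be the convolution of $\chi$ with the uniform distributions on $X$ and on $\{0,\dots,q-1\}^d$. Then $0\le\omega\le1$, the support of $\omega$ lies in $W$, and $v=\sum_x\omega(x)=(1-o(1))|Q|$. For $|y|\le2\ell'$ define
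\[
\bar\phi(y)=\frac1v\sum_x\omega(x)\phi(x+y)=\frac{\ell'^d}{\ell^dv}\sum_x\chi(x)\tilde\psi(x+y).
\]
Summation by parts and \eqref{BV} give $|\nabla_i\nabla_j\bar\phi|\le C/L$. With $\theta=\nabla\bar\phi(0)$ we therefore have $|\nabla\bar\phi-\theta|\le C\ell/L$ on $B$. Translation invariance of $A$ and Lemma \ref{basic}(a) yield
\[
\frac1v\sum_x\omega(x)h(x)\ge\ell'^{-d}F_t(A[B]_{\bar\phi})\ge\ell'^{-d}F_t(A_\theta[B])-C\ell/L .
\]

\emph{Step 4: linear gauges.}
The rows of $A_\theta$ indexed by $X$ are supported in $B$. Keeping the terms with $I=X$ in \eqref{CB} gives
\[
F_t(A_\theta[B])\ge\tfrac12\log\det\big((A_\theta A_\theta^*)[X]\big)-\Lambda|B\setminus X| .
\]
Apply Jensen's inequality to the spectral measures of $A_\theta A_\theta^*$ in an orthonormal eigenbasis of $(A_\theta A_\theta^*)[X]$. It shows that the first term is at least $|X|\log\Det A_\theta\ge|X|u_T(z)$.

It follows that $\sum_x\omega(x)h(x)\ge(u_T(z)-o(1))|Q|$. Moreover $\sum_{x\in W}(1-\omega(x))h(x)\ge-\Theta(|Q|-v)$. Inserting both bounds into \eqref{cubes}, we obtain
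\[
|Q|^{-1}F_t(A[Q]_\phi)\ge u_T(z)-\epsilon(z)-o(1),
\]
uniformly in $\phi$ and in the points $z$ under consideration. Since $\Theta$ is arbitrary, \eqref{goal} follows.
\end{proof}

The next example shows that the noise cannot be omitted, and that $e^{-o(n)}$ cannot be replaced by $e^{-O(n)}$.

\begin{Example}\label{ex}
Let $p(w)=w_1+w_1^{-1}+w_2^2+w_2^{-1}$ and $Q_n=\{1,\dots,n\}^2$. Denote by $\rho(\theta,\zeta)$ the Ronkin function of $w^2+w^{-1}-\zeta$. Let $l_1\le l_2\le l_3$ be the logarithms of the moduli of the roots of $w^3-\zeta w+1$. By Jensen's formula, $\rho(\theta,\zeta)=\sum_i\max(\theta,l_i)-\theta$. Its minimum $v(\zeta)=-l_1\ge0$ is attained exactly for $\theta\in[l_1,l_2]$.

The matrix $T[Q_n]$ is unitarily equivalent to $\bigoplus_{j=1}^n(T_n'+\lambda_j)$. Here $\lambda_j=2\cos\frac{\pi j}{n+1}$, and $T_n'$ is the $n\times n$ Toeplitz matrix with symbol $w^2+w^{-1}$. The noise moves each singular value by at most $\sigma_n$. So for $|z|\le1$ and $\sigma_n\le1$,
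\[
|\det((T+\sigma_n\xi)[Q_n]-z)|\le\prod_{j=1}^n\big(|\det(T_n'+\lambda_j-z)|+\sigma_nC^n\big).
\]
As above, $\limsup_nU(T_n',\zeta)\le v(\zeta)$. Since $v$ is continuous, Hartogs' lemma makes this bound locally uniform. If $0\le\sigma_n\le C^{-n}$, it follows that
\[
\limsup_{n\to\infty}U_n(z)\le\int_0^\pi\min_\theta\rho(\theta,z-2\cos\alpha)\,\frac{d\alpha}\pi .
\]
The integral in \eqref{ronkin} is convex and even in $\theta_1$. Therefore
\[
u_T(z)=\min_\theta\int_0^\pi\rho(\theta,z-2\cos\alpha)\,\frac{d\alpha}\pi .
\]
The interval $[l_1,l_2]$ equals $\{0\}$ at $\zeta=0$, and $\{-\frac13\log2\}$ at $\zeta=3\cdot2^{-2/3}<2$. For $z$ near $0$, no single $\theta$ is therefore optimal for almost all $\alpha$, and $u_T(z)$ is strictly larger than the preceding bound. Hence the eigenvalue distributions do not converge to $\nu_T$.
\end{Example}

\subsection{Periodic boundary conditions}
Let $T$ be as above, and let $V$ be a regular diagonal kernel with bounded i.i.d.\ entries. Put $H=T+V$, and let $H_N$ be the corresponding matrix on the torus $(\ZZ/N\ZZ)^d$. The Hatano--Nelson model is the case where $V$ is real and $p(w)=\sum_j(e^{g_j}w_j+e^{-g_j}w_j^{-1})$.

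\begin{Theorem}\label{torus}
As $N\to\infty$, the measures $\nu(H_N)$ converge weakly in probability to the Brown measure $\frac1{2\pi}\Delta_z\log\Det(H-z)$.
\end{Theorem}
\begin{proof}
Fix $z$ and put $A=H-z$, $A_N=H_N-z$ and $\gamma(\theta)=\log\Det A_\theta$. By polynomial approximation and the law of large numbers, $N^{-d}F_t(A_N)\to D_t(A)$ in $L^1$. Hence $\EE(U(H_N,z)-\gamma(0))^+\to0$. In view of \eqref{w2} and Lemma \ref{potential}, it suffices to show that
\begin{equation}\label{torusgoal}
\liminf_{N\to\infty}N^{-d}\,\EE\hF_t(A_N)\ge\gamma(0)\qquad\text{for every }t>0 .
\end{equation}

The function $\gamma$ is convex by Lemma \ref{basic}(a), and finite since $\gamma\ge u_H(z)$. It satisfies $\gamma(\theta)\le C+\max_{k\in\mathcal N}(-\theta\cdot k)$. A subgradient at $0$ is therefore of the form $-J$ with $J\in\mathcal N$, and
\[
\gamma(\theta)+\theta\cdot J\ge\gamma(0)\qquad\text{for all }\theta .
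\]
Write $J=\sum_k\lambda_kk$ as a convex combination of the vertices.

We repeat the construction of Proposition \ref{limit} on the torus. Take a subsequence realising the lower limit, and functions $\phi_N$ which attain $\hF_t(A_N)$ up to an error one. Seen from a uniformly chosen point, $H_N$ and the increments of $\phi_N$ converge in law along a further subsequence. The limit consists of $H$ and a gauge field $\phi$, whose mean we call $\theta$.

Let $B$ be a cube of side length $\ell$, and put $X=B^{-r}$ and
\[
m_N(x)=\sum_k\lambda_k\sum_{y\in x+X}\big(\phi_N(y)-\phi_N(y+k)\big).
\]
The sum of $m_N$ over the torus vanishes. The torus contains $\lfloor N/(\ell+r)\rfloor^d$ separated translates of $B$. We use Lemma \ref{basic}(c) for $K_N=(A_N)_{\phi_N}$ and average over all shifts of this family:
\[
F_t(K_N)-N^d\log t\ge\frac{\lfloor N/(\ell+r)\rfloor^d}{N^d}\sum_x\big(f(K_N,x+B)-m_N(x)\big).
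\]
By \eqref{frozen} the summands are bounded from below, uniformly in $N$. Fatou's lemma shows that the left hand side of \eqref{torusgoal} is at least
\[
\log t+(\ell+r)^{-d}\big(\EE f(A_\phi,B)+|X|\,\theta\cdot J\big).
\]
As $\ell\to\infty$ this tends to $D_t(A_\phi)+\theta\cdot J$. By Proposition \ref{gauge} the latter is at least $\gamma(\theta)+\theta\cdot J\ge\gamma(0)$.
\end{proof}

\subsection{Non-abelian groups}
For the discrete Heisenberg group we have $\Hom(G,\RR)\cong\RR^2$. By Theorems \ref{ergthm} and \ref{ids}, the IDS of every regular irreducible $H$ on this group is given by \eqref{intro}, with an infimum over two real parameters.

If $G$ is amenable with finite abelianisation, then $\Hom(G,\RR)=0$. For every irreducible periodic operator on such a group, the zero noise limit $\nu_H$ is the Brown measure.

\subsection{Percolation Hamiltonians}
Let $H_0$ be the adjacency kernel of an invariant ergodic percolation on the oriented edges of a Cayley graph of $G$. Theorem \ref{ids} does not require irreducibility, so the IDS of $H_0+\sigma\xi$ exists for every $\sigma>0$. If both orientations of each edge are kept or deleted together, then $H_0+\sigma\xi$ is symmetric, also for complex $\xi$. Its IDS is then the Brown measure.

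\section{Open problems}

\subsection*{Discrete disorder}
\begin{itemize}
\item A potential with finitely many values is not regular, and we treat it only in the limit of vanishing noise. Does Theorem \ref{ids}(a) hold for $T+V$ with a non-constant i.i.d.\ potential of this kind? Only Proposition \ref{wegner} would have to be replaced.
\end{itemize}

\subsection*{Geometry of the group and of the F\o lner sets}
\begin{itemize}
\item For random operators on general amenable groups we have identified $u_H$ as an infimum over companions. Does \eqref{formula} hold for all irreducible operators $T+V$ with $T$ periodic and $V$ i.i.d.?
\item Example \ref{ex} relies on the product structure of squares. Does Theorem \ref{toeplitz} hold without noise for Euclidean balls?
\end{itemize}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{basic}]
(a) By \eqref{CB}, $2F_t(M_\phi)$ is the logarithm of a non-negative combination of exponentials of linear functions, hence convex. If $\det M[I,J]\ne0$, there is a bijection from $I$ to $J$ along non-zero entries of $M$. This bounds $|\psi(I)-\psi(J)|$ by the stated sum. For the last claim use $|\psi(I)-\psi(J)|\le2\|\psi\|_\infty|Q\setminus I|$.

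(b) The term $I=J=Q$ in \eqref{CB} is $|\det M|^2$. Corresponding singular values of $M$ and $M'$ differ by at most $\|M'-M\|$, and $v\mapsto\frac12\log(t^2+v^2)$ has Lipschitz constant at most $1/t$.

(c) We have $e^{2f(K,Q)}=\sum_{I,J\subseteq Q,\,|I|=|J|}t^{-2|I|}|\det K[I,J]|^2$. This shows that $f$ is non-negative and monotone. On a union of separated sets the matrix is block diagonal, which gives additivity. Appending a row or a column $v$ to a rectangular matrix $M$ multiplies $\det(1+MM^*)=\det(1+M^*M)$ by at most $1+\|v\|^2$. Adding the points of $Q\setminus Q'$ one at a time yields the upper bound.

(d) We use a standard random partition. Choose a finite set $E$ with $|E^{-r}|\ge(1-\epsilon)|E^{+r}|>0$, and let $R$ be its diameter. Give the elements $a\in G$ independent uniform labels. Assign each point $x$ to that $a$ with $x\in aE$ whose label is smallest. Let $Y$ be the set of those $x$ for which all points of $xB_r$ are assigned to the same $a$.

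We have $x\in Y$ exactly if, among the translates $aE$ meeting $xB_r$, the one with the smallest label contains $xB_r$. This has probability $|E^{-r}|/|E^{+r}|\ge1-\epsilon$. The assignment divides $Y$ into separated cells of diameter at most $R$. Let $C(x)$ be the cell of $x\in Y$, and put
\[
g(K)=\EE\big(\mathbf 1_{\{e\in Y\}}\,f(K,C(e))/|C(e)|\big),
\]
where the expectation refers to the labels. This is a continuous function of $K[B_R]$.

Cells meeting $Q^{-R}$ lie in $Q$, and cells meeting $Q$ lie in $Q^{+R}$. Therefore (c) gives
\[
\sum_{x\in Q^{-R}\cap Y}\frac{f(K,C(x))}{|C(x)|}\le f(K,Q)\le\sum_{x\in Q^{+R}\cap Y}\frac{f(K,C(x))}{|C(x)|}+\sum_{x\in Q\setminus Y}b(K^x).
\]
The law of the cells is translation invariant, so taking expectations proves (d).
\end{proof}

\end{document}
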